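\documentclass[11pt,a4paper]{article}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bN}{\mathbf N}
\newcommand{\fin}{\leavevmode\unskip\nobreak\hfill$\lozenge$}
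\setlist[enumerate]{label=(\arabic*),nosep}

\title{On generic homeomorphisms of the Hilbert cube\\ and other Peano continua}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Hilbert cube, compact connected manifolds of dimension at least two, the Menger curve and the Sierpi\'nski carpet have no generic homeomorphism. In their homeomorphism groups, even the set of all factors of a fixed system on a Peano continuum is meagre.
\end{abstract}

\section{Introduction}
A compact metric space $X$ has a \emph{generic homeomorphism} if some conjugacy class of the Polish group $\Homeo(X)$ is comeagre. In the sense of Baire category, such a space carries only one invertible dynamical system. This is so for the Cantor set \cite{KR07,AGW08}, for the Wa\.zewski dendrite of infinite order \cite{Duc20} and, if only increasing maps are allowed, for the interval \cite{KT01}.

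A weaker requirement, called the \emph{Rokhlin property}, is that some conjugacy class be dense. Glasner and Weiss \cite{GW01} established it for the Hilbert cube and for the orientation-preserving homeomorphisms of even-dimensional spheres. This leaves the question whether these groups have a comeagre class, which is the \emph{strong Rokhlin property} of \cite{GW08}. Much is known about typical homeomorphisms of such spaces. They have infinite entropy \cite{Yan80,GW01}, and on manifolds their attractors and chain recurrent sets are described in detail in \cite{AHK03}. These results give properties which typical homeomorphisms share, so they do not tell us whether two of them are conjugate. To our knowledge, the question has remained open both for the Hilbert cube and for the spheres.

We answer it in the negative.

\begin{mainthm}
Let $X$ be the Hilbert cube (or any compact connected Hilbert cube manifold), a compact connected manifold of dimension at least two (possibly with boundary), the Menger curve, or the Sierpi\'nski carpet. Then every conjugacy class in $\Homeo(X)$ is meagre.

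Moreover, if $g$ is any continuous self-map of any Peano continuum, then the factors of $g$ form a meagre subset of $\Homeo(X)$.

\textup{(See Theorem~\ref{thm:factors} and Proposition~\ref{prop:examples}.)}\fin
\end{mainthm}

In particular, these groups have no generic tuples of any length, and no system on a Peano continuum has all homeomorphisms of the square among its factors. The circle does have non-meagre conjugacy classes \cite{AHK03}. So among compact connected manifolds of positive dimension, such classes occur exactly in dimension one.

The proof works for any Peano continuum without local cut points and any closed group of its homeomorphisms which can move points and shrink neighbourhoods locally. If the group can only move points locally, we still show that an element with a non-meagre conjugacy class has zero entropy (Theorem~\ref{thm:entropy}).

Our proof has a parallel in the work of Kaplan, Rzepecki and Siniora \cite{KRS21} on the universal homogeneous meet-tree. There, a generic automorphism exists because a finite amount of information can be made to determine entire orbits. A generic pair does not exist, because for two maps this is impossible: one can follow an orbit to a point where a choice is still free, and make that choice in two irreconcilable ways. (This argument builds on work of Hodkinson, Truss \cite{Tru07} and Siniora on $(\mathbf Q,<)$.)

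Our argument resembles the second one, but concerns a single map, with its past and its future in place of the two automorphisms. We find a point all of whose neighbourhoods become large both in the past and in the future. Near this point, an arbitrarily small perturbation decides how pasts are matched with futures. Only finitely many matchings can be told apart by looking at individual orbits, so we look at connected sets instead. We count how many connected sets, each staying small for $n$ steps, are needed to cover the space. For a suitable fixed $n$, this number can be made as large as we like.

Section~\ref{sec:prelim} collects what we need about Peano continua and their groups. Section~\ref{sec:count} introduces the count and the points just mentioned, which we call crossings. In Section~\ref{sec:irrec} we construct irreconcilable perturbations at a crossing, and in Section~\ref{sec:find} we show that crossings can be created so that they survive perturbation. Section~\ref{sec:main} contains the general theorem and checks its hypotheses for the spaces listed above.

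Several ingredients have precedents. Creating robust dynamics near a periodic orbit by a local perturbation is the method of \cite{Yan80,AHK03}. Generic growth faster than any prescribed function appears, for periodic points of diffeomorphisms, in Kaloshin's work \cite{Kal00}. Our local transitivity is a weak form of notions used by Brechner \cite{Bre66} and by Gutman, Tsankov and Zucker \cite{GTZ21}. The absence of local cut points also underlies the work of Basso, Codenotti and Vaccaro \cite{BCV24} on a different genericity problem, that of generic maximal chains of subcontinua.

We do not know whether shrinking neighbourhoods is really needed.

\begin{question}
Let $G$ be a closed, locally transitive group of homeomorphisms of a Peano continuum without local cut points. Must every conjugacy class of $G$ be meagre?
\end{question}

Our count is finite only because of local connectedness. So we can say nothing about the pseudo-arc, which has a dense conjugacy class by a theorem of Bice and Malicki \cite{BM24}.

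\begin{question}
Does the pseudo-arc have a generic homeomorphism?
\end{question}

\section{Preliminaries}\label{sec:prelim}
\subsection*{Peano continua}
A \emph{Peano continuum} is a compact, connected, locally connected metric space with more than one point. We write $d$ for the metric. A point $x$ is a \emph{local cut point} if $W\setminus\{x\}$ is disconnected for some connected open $W\ni x$.

\begin{fact}\label{fact:peano}
Let $X$ be a Peano continuum and let $W\subseteq X$ be connected and open.
\begin{enumerate}
\item $W$ is arcwise connected, and the components of open subsets of $X$ are open.
\item Each finite subset of $W$ lies in a connected open set whose closure is contained in $W$.
\item If $X$ has no local cut points, then $W\setminus F$ is connected for every finite $F$.
\item If $x$ has arbitrarily small neighbourhoods $N$ with $N\setminus\{x\}$ connected, then $x$ is not a local cut point.
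\end{enumerate}
\end{fact}
\begin{proof}
For (1), see \cite[Chapter VIII]{Nad92}. For (2), join the points by arcs in $W$ and cover these arcs by finitely many small connected open sets. Item (3) follows by induction on $|F|$. For (4), suppose that $x\in W$ and that $W\setminus\{x\}$ splits into two nonempty open sets. One of them contains $N\setminus\{x\}$ for a suitable $N$, and adding $x$ to it gives a splitting of $W$.
\end{proof}

\subsection*{Groups of homeomorphisms}
From here to the end of Theorem~\ref{thm:factors}, \emph{$X$ is a Peano continuum without local cut points and $G$ is a closed subgroup of $\Homeo(X)$}.

The metric $\rho(f,g)=\max_x d(f(x),g(x))$ induces the Polish group topology of $G$. For an open $W\subseteq X$, let $G_W$ be the group of those $h\in G$ which are the identity outside $W$. For $h\in G_W$ we have $h(W)=W$ and $\rho(hg,g)\leq\diam W$ for all $g\in G$.

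\begin{definition}\label{def:mobile}
Let $x\in X$.
\begin{itemize}[nosep]
\item The point $x$ is \emph{mobile} if for every connected open $W\ni x$, its $G_W$-orbit is dense in $W$.
\item It is \emph{contracting} if it is mobile and every open $W\ni x$ contains a neighbourhood $B$ of $x$ which can be mapped into any given neighbourhood of $x$ by an element of $G_W$.
\item The group $G$ is \emph{locally transitive} if mobile points are dense in $X$, and \emph{locally contracting} if contracting points are dense in $X$.\fin
\end{itemize}
\end{definition}

\begin{remark}\label{rem:mobile}
Since $gG_Wg^{-1}=G_{g(W)}$, the sets of mobile points and of contracting points are $G$-invariant.

Suppose that $x$ is contracting, $W\ni x$ is connected and open, and $B$ is as in the definition. Then $G_W$ can map $B$ into any nonempty open $O\subseteq W$. Indeed, choose $u\in G_W$ with $u(x)\in O$, map $B$ into $u^{-1}(O)$, and apply $u$.\fin
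\end{remark}

\begin{lemma}\label{lem:move}
Let $W$ be connected and open, let $x_1,\dots,x_r\in W$ be distinct mobile points, and let $O_1,\dots,O_r\subseteq W$ be nonempty and open. Then some $h\in G_W$ satisfies $h(x_i)\in O_i$ for all $i$.
\end{lemma}
\begin{proof}
We move the points one at a time. At step $i$, let $W_i$ be $W$ with the current positions of the other $r-1$ points removed. It is open, it meets $O_i$, and it is connected by Fact~\ref{fact:peano}(3). So an element of $G_{W_i}$ takes the $i$-th point into $O_i$, and it fixes the others.
\end{proof}

\begin{lemma}\label{lem:periodic}
If $G$ is locally transitive, then for comeagre many $g\in G$, the set of periodic points of $g$ is meagre in $X$.
\end{lemma}
\begin{proof}
Fix $k\geq1$ and a nonempty open $O\subseteq X$. The set of $g\in G$ such that $g^k$ is not the identity on $O$ is open. As $X$ has a countable base, it suffices to show that this set is dense.

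Take $g\in G$ and a mobile $x\in O$. Suppose that for some $j\leq k$ the points $x,\dots,g^{j-1}(x)$ are distinct, while $g^j(x)$ is one of them. Then $g^j(x)=x$. Choose a small connected open $W\ni x$ missing $g(x),\dots,g^{j-1}(x)$, and $h\in G_W$ with $h(x)\neq x$. The $hg$-orbit of $x$ begins with the $j+1$ distinct points $x,g(x),\dots,g^{j-1}(x),h(x)$. After at most $k$ such perturbations, each as small as we wish, the $k$-th iterate moves $x$.
\end{proof}

\subsection*{Non-meagre conjugacy classes}
The next definition is a metric version of the irreconcilable extensions of \cite{KRS21}.

\begin{definition}
Let $\eta>0$. Nonempty open sets $U_1,U_2\subseteq G$ are \emph{$\eta$-irreconcilable} if $\varphi U_1\varphi^{-1}\cap U_2=\emptyset$ for all $\varphi\in G$ with $\rho(\varphi,\id)<\eta$.\fin
\end{definition}

The following standard fact corresponds to the necessity of weak amalgamation for the existence of generics; compare \cite{KR07}.

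\begin{fact}\label{fact:reconcile}
If the conjugacy class of $g\in G$ is not meagre, then for each $\eta>0$, some neighbourhood of $g$ does not contain two $\eta$-irreconcilable open sets.
\end{fact}
\begin{proof}
Write $\varphi\cdot f$ for $\varphi f\varphi^{-1}$, and put $V_t=\{\varphi\in G\mid\rho(\varphi,\id)<t\}$. Then $V_t=V_t^{-1}$ and $V_tV_t\subseteq V_{2t}$. Countably many left translates of $V_{\eta/4}$ cover $G$, so $V_{\eta/4}\cdot g$ is not meagre. Hence it is dense in some nonempty open set $U'$. Choose $v\in V_{\eta/4}$ with $v\cdot g\in U'$. Then $U=v^{-1}\cdot U'$ is a neighbourhood of $g$ in which $V_{\eta/2}\cdot g$ is dense. Given nonempty open $U_1,U_2\subseteq U$, choose $\varphi_i\in V_{\eta/2}$ with $\varphi_i\cdot g\in U_i$. The element $\varphi_2\varphi_1^{-1}\in V_\eta$ conjugates a point of $U_1$ into $U_2$.
\end{proof}

\section{Counting connected sets}\label{sec:count}
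\begin{definition}
Let $g$ be a continuous self-map of a Peano continuum $Y$, let $\eps>0$ and $n\in\bN$. A set $C\subseteq Y$ is \emph{$(g,\eps,n)$-small} if $\diam g^i(C)\leq\eps$ for all $0\leq i\leq n$. We write $\kappa(g,\eps,n)$ for the least number of \emph{connected} $(g,\eps,n)$-small sets which cover $Y$.\fin
\end{definition}

Every point has a connected $(g,\eps,n)$-small neighbourhood, so $\kappa(g,\eps,n)$ is finite. It is non-decreasing in $n$ and non-increasing in $\eps$. Recall that $f\in\Homeo(X)$ is a \emph{factor} of $g$ if $\pi g=f\pi$ for some continuous surjection $\pi\colon Y\to X$.

\begin{lemma}\label{lem:kappa}
Let $f,f',\varphi\in\Homeo(X)$ and $\eps,\eta>0$.
\begin{enumerate}
\item If $\rho(f^i,(f')^i)\leq\eta$ for all $0\leq i\leq n$, then $\kappa(f',\eps+2\eta,n)\leq\kappa(f,\eps,n)$.
\item If $\rho(\varphi,\id)\leq\eta$, then $\kappa(\varphi f\varphi^{-1},\eps+2\eta,n)\leq\kappa(f,\eps,n)$ for all $n$.
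\item If $f$ is a factor of $g$, then there is $\eps'>0$ such that $\kappa(f,\eps,n)\leq\kappa(g,\eps',n)$ for all $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), every $(f,\eps,n)$-small set is $(f',\eps+2\eta,n)$-small. In (2), its image under $\varphi$ is $(\varphi f\varphi^{-1},\eps+2\eta,n)$-small. In (3), choose $\eps'$ so that the factor map $\pi$ sends sets of diameter at most $\eps'$ to sets of diameter at most $\eps$. Then $\pi$ sends connected $(g,\eps',n)$-small sets to connected $(f,\eps,n)$-small sets, and it sends covers to covers.
\end{proof}

For fixed $n$ and $\eta$, the hypothesis of (1) is symmetric in $f$ and $f'$, and it holds for all $f'$ close enough to $f$. We will use it in both directions.

\begin{definition}
A point $z\in X$ is an \emph{$\eps$-crossing} of $f\in\Homeo(X)$ if for every neighbourhood $W$ of $z$ there are $m,n\geq1$ with $\diam f^{-m}(W)>\eps$ and $\diam f^{n}(W)>\eps$.\fin
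\end{definition}

For example, a hyperbolic saddle is an $\eps$-crossing for small $\eps$. Positive entropy is another source of crossings.

\begin{lemma}\label{lem:entropy}
If $f\in\Homeo(X)$ has positive topological entropy, then it has an $\eps$-crossing for some $\eps>0$.
\end{lemma}
\begin{proof}
Suppose that $f$ has no $\eps$-crossing. Then $X$ is covered by finitely many, say $r$, open sets $W$, each of which satisfies $\diam f^i(W)\leq\eps$ either for all $i\geq0$ or for all $i\leq0$.

Call a set \emph{$n$-separated} if any two of its points $x\neq y$ satisfy $d(f^i(x),f^i(y))>\eps$ for some $0\leq i<n$. Let $s(n)$ be the largest size of such a set. Let $S$ be $2n$-separated, and put $S_W=S\cap f^{-n}(W)$. If $W$ is of the first kind, then $S_W$ is $n$-separated. If it is of the second kind, then $f^n(S_W)$ is. Hence $s(2n)\leq r\,s(n)$, and $s$ grows at most polynomially. If this holds for every $\eps$, the entropy of $f$ is zero.
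\end{proof}

\section{Irreconcilable perturbations}\label{sec:irrec}
Throughout this section, $G$ is locally transitive. In the following lemma, one should think of $A_0,A_1$ as sets with distant pasts, and of $B_0,B_1$ as sets with distant futures.

\begin{lemma}\label{lem:separate}
Let $W\subseteq X$ be connected and open, let $A_0,A_1,B_0,B_1\subseteq W$ be nonempty and open, and let $N\geq1$. Then there are $h\in G_W$ and distinct points $x_1,\dots,x_N\in h(A_0)\cap B_0$ such that every connected subset of $X$ containing two of these points meets $h(A_1)\cup B_1$.
\end{lemma}
\begin{proof}
By moving a mobile point of $A_1$ into $B_1$, we find $u\in G_W$ such that the open set $O=u(A_1)\cap B_1$ is nonempty.

\begin{claim}
There are nonempty connected open sets $D_1,\dots,D_N$ with pairwise disjoint closures contained in $O$, and closed sets $E,E'$ with $E\cup E'=\bigcup_i\partial D_i$, such that:
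\begin{itemize}[nosep]
\item some component $Z$ of $W\setminus E$ contains every $D_i$ and meets $u(A_0)$,
\item some component $Z'$ of $W\setminus E'$ contains every $D_i$ and meets $B_0$.
\end{itemize}
\end{claim}
\begin{proof}[Proof of the claim]
The set $O$ contains an arc, and hence pairwise disjoint arcs $L_1,\dots,L_N$. Choose a point $y_i\in L_i$ other than an endpoint. It divides $L_i$ into two arcs $L_i^-$ and $L_i^+$, whose other endpoints we call $l_i^-$ and $l_i^+$.

The open set $W'=W\setminus\{y_1,\dots,y_N\}$ is arcwise connected by Fact~\ref{fact:peano}. Pick $a\in u(A_0)\cap W'$ and $b\in B_0\cap W'$. Join each $l_i^-$ to $a$ and each $l_i^+$ to $b$ by a path in $W'$. Let $\Gamma$ be the union of the arcs $L_i^-$ and the paths to $a$, and let $\Gamma'$ be the union of the arcs $L_i^+$ and the paths to $b$. Both are compact connected subsets of $W$.

Choose connected open sets $D_i\ni y_i$ with pairwise disjoint closures contained in $O$. Take them so small that $\overline{D_i}$ misses all the chosen paths and all $L_j$ with $j\neq i$. Put $S=\bigcup_i\partial D_i$. Then $\Gamma\cap\partial D_i\subseteq L_i^-$ and $\Gamma'\cap\partial D_i\subseteq L_i^+$. Since $L_i^-\cap L_i^+=\{y_i\}\subseteq D_i$, we get $\Gamma\cap\Gamma'\cap S=\emptyset$. Define
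\[
E=\{x\in S\mid d(x,\Gamma)\geq d(x,\Gamma')\},\qquad
E'=\{x\in S\mid d(x,\Gamma)\leq d(x,\Gamma')\}.
\]
These sets are closed, their union is $S$, and $E\cap\Gamma=E'\cap\Gamma'=\emptyset$. Each $D_i$ misses $S$ and meets both $\Gamma$ and $\Gamma'$. So $\Gamma\cup\bigcup_iD_i$ is a connected subset of $W\setminus E$ containing $a$, and $\Gamma'\cup\bigcup_iD_i$ is a connected subset of $W\setminus E'$ containing $b$. Let $Z$ and $Z'$ be the components containing these two sets.
\end{proof}

Choose mobile points $p_i\in D_i$. By Lemma~\ref{lem:move}, there are $k\in G_Z$ and $k'\in G_{Z'}$ such that $k(p_i)\in u(A_0)$ and $k'(p_i)\in B_0$ for all $i$. Note that $k$ fixes $E$ pointwise and $k'$ fixes $E'$ pointwise. Put
\[
h=k'k^{-1}u\in G_W,\qquad x_i=k'(p_i).
\]
Then $h^{-1}k'=u^{-1}k$, so $h^{-1}(x_i)\in A_0$. Thus $x_i\in h(A_0)\cap B_0$.

Let $C$ be a connected set containing $x_i$ and $x_j$, where $i\neq j$. The connected set $(k')^{-1}(C)$ contains $p_i\in D_i$ and $p_j\notin D_i$, so it contains some $y\in\partial D_i$. In particular, $y\in O$ and $k'(y)\in C$. If $y\in E$, then $h^{-1}k'(y)=u^{-1}(y)\in A_1$, so $k'(y)\in h(A_1)$. If $y\in E'$, then $k'(y)=y\in B_1$.
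\end{proof}

\begin{proposition}\label{prop:unbounded}
Suppose that $f\in G$ has an $\eps$-crossing, and let $U$ be a neighbourhood of $f$ in $G$. Then there is $L\in\bN$ such that $\kappa(\,\cdot\,,\eps,L)$ is unbounded on $U$.
\end{proposition}
\begin{proof}
Choose $\delta>0$ such that $U$ contains the open ball of radius $2\delta$ around $f$. Let $W_0$ be a connected open neighbourhood of the crossing with $\diam W_0<\delta$. There are $m,n\geq1$ and points $a_0,a_1,b_0,b_1\in W_0$ such that the inequalities
\begin{equation}\label{eq:far}
d(g^{-m}(a_0),g^{-m}(a_1))>\eps,\qquad d(g^{n}(b_0),g^{n}(b_1))>\eps
\end{equation}
hold for $g=f$. We will show that $L=m+n$ works.

The conditions \eqref{eq:far} are open in $g$ and in the four points. By Lemma~\ref{lem:periodic}, we may fix $g\in G$ which satisfies them, has $\rho(g,f)<\delta$, and whose periodic points form a meagre set. Countable subsets of $X$ are also meagre. So after moving the four points slightly, one at a time, we may assume that they lie on four distinct infinite $g$-orbits. Then none of them belongs to the finite set
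\[
F=\{g^{-i}(a_t)\mid 1\leq i\leq m,\ t=0,1\}\cup\{g^{j}(b_t)\mid 1\leq j\leq n,\ t=0,1\}.
\]
By Fact~\ref{fact:peano}(2) and (3), they lie in a connected open set $W$ with $\overline W\subseteq W_0\setminus F$. Choose open sets $A_t\ni a_t$ and $B_t\ni b_t$ inside $W$, so small that:
\begin{itemize}[nosep]
\item $g^{-i}(A_t)\cap W=\emptyset$ for $1\leq i\leq m$, and $g^j(B_t)\cap W=\emptyset$ for $1\leq j\leq n$,
\item $\dist(g^{-m}(A_0),g^{-m}(A_1))>\eps$ and $\dist(g^n(B_0),g^n(B_1))>\eps$.
\end{itemize}

Given $N$, take $h\in G_W$ and $x_1,\dots,x_N$ as in Lemma~\ref{lem:separate}, and put $f'=hg$. Then $\rho(f',f)<2\delta$, so $f'\in U$. Since $h$ is the identity outside $W$, the first bullet gives
\[
(f')^{-m}=g^{-m}h^{-1}\ \text{ on }h(A_0\cup A_1),\qquad (f')^{n}=g^{n}\ \text{ on }B_0\cup B_1.
\]
Let $C$ be a connected set containing two of the points $x_i$. It meets $h(A_0)$ and $B_0$, and it meets at least one of $h(A_1)$ and $B_1$. By the second bullet, $\diam (f')^{-m}(C)>\eps$ or $\diam (f')^{n}(C)>\eps$. Hence no connected $(f',\eps,m+n)$-small set contains two of the $N$ points $(f')^{-m}(x_i)$, and $\kappa(f',\eps,m+n)\geq N$.
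\end{proof}

\begin{corollary}\label{cor:irrec}
If $g\in G$ has an $\eps$-crossing, then every neighbourhood of $g$ contains two $\eps/8$-irreconcilable open sets.
\end{corollary}
\begin{proof}
Let $U\ni g$ be open, and let $L$ be given by Proposition~\ref{prop:unbounded}. Put $N=\kappa(g,\eps/4,L)$, and choose $f\in U$ with $\kappa(f,\eps,L)>N$. By Lemma~\ref{lem:kappa}(1), there are open sets $U_1,U_2\subseteq U$, containing $g$ and $f$ respectively, such that
\[
\kappa(\,\cdot\,,\eps/2,L)\leq N\ \text{ on }U_1,\qquad \kappa(\,\cdot\,,3\eps/4,L)>N\ \text{ on }U_2.
\]
If $\rho(\varphi,\id)<\eps/8$, then Lemma~\ref{lem:kappa}(2) gives $\kappa(\,\cdot\,,3\eps/4,L)\leq N$ on $\varphi U_1\varphi^{-1}$. So this set misses $U_2$.
\end{proof}

\begin{theorem}\label{thm:entropy}
If $G$ is locally transitive and the conjugacy class of $g\in G$ is not meagre, then $g$ has zero topological entropy.
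\end{theorem}
\begin{proof}
By Fact~\ref{fact:reconcile} and Corollary~\ref{cor:irrec}, $g$ has no $\eps$-crossing for any $\eps>0$. Now apply Lemma~\ref{lem:entropy}.
\end{proof}

\section{Finding crossings}\label{sec:find}
We now look for open subsets of $G$ on which crossings exist at one fixed scale. The model is an attractor containing two smaller ones, with an arc outside it which meets both of their basins.

\begin{lemma}\label{lem:saddle}
Let $T,T_0,T_1\subseteq X$ be compact with $T_0\cap T_1=\emptyset$. Let $\gamma\subseteq T$ be an arc with endpoints $v_0,v_1$. Let $\Omega,P_0,P_1$ be nonempty open sets with $\overline\Omega\subseteq T\setminus\gamma$ and $\overline{P_i}\subseteq\Int T_i$. Fix $\eps>0$ smaller than both $\dist(\gamma,\Omega)$ and $\dist(P_0,X\setminus T_0)$. If $r\in\Homeo(X)$ satisfies
\begin{equation}\label{eq:saddle}
r(T)\subseteq\Omega,\qquad r(T_0\cup\{v_0\})\subseteq P_0,\qquad r(T_1\cup\{v_1\})\subseteq P_1,
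\end{equation}
then $r$ has an $\eps$-crossing.
\end{lemma}
\begin{proof}
Put $R_i=\bigcup_{j\geq0}r^{-j}(P_i)$. Since $r(P_i)\subseteq P_i$, this is the set of points whose forward orbit eventually stays in $P_i$. So $R_0$ and $R_1$ are disjoint open sets, $r(R_i)=R_i$, and $T_i\cup\{v_i\}\subseteq R_i$. The arc $\gamma$ meets $R_0$ and its complement, so it contains a point $x\in\partial R_0$. Let $z$ be an accumulation point of the sequence $(r^j(x))_{j\geq1}$, and let $W$ be a neighbourhood of $z$.

The set $\partial R_0$ is closed and invariant, so it contains the orbit of $z$. This orbit therefore misses $T_0$. On the other hand, $W$ contains a point of $R_0$, and the image of this point under $r^n$ lies in $P_0$ for all large $n$. Hence $\diam r^n(W)>\eps$ for such $n$.

Next, $x\in T$ and $r(T)\subseteq T$, so $z\in r^j(T)$ for all $j\geq0$. Thus $r^{-m}(z)\in r(T)\subseteq\Omega$ for all $m\geq0$. Choose $m\geq1$ with $r^m(x)\in W$. Then $r^{-m}(W)$ contains both $x\in\gamma$ and $r^{-m}(z)\in\Omega$, so its diameter exceeds $\eps$.
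\end{proof}

\begin{proposition}\label{prop:crossings}
Suppose that $G$ is locally contracting. Then every nonempty open subset of $G$ contains a nonempty open set $U$ such that, for some $\eps>0$, every $f\in U$ has an $\eps$-crossing.
\end{proposition}
\begin{proof}
The conditions \eqref{eq:saddle} are open in $r$, and an $\eps$-crossing of $f^p$, for $p\geq1$, is an $\eps$-crossing of $f$. So given $g\in G$ and $\delta>0$, it suffices to find $f\in G$ with $\rho(f,g)<\delta$ such that some $r=f^p$ satisfies \eqref{eq:saddle} for suitable sets.

\emph{A return map.} Let $W'$ be a connected open neighbourhood of an accumulation point of some forward $g$-orbit, with $\diam W'<\delta$. That orbit visits $W'$ infinitely often. So there are $y\in W'$ and $p\geq1$ such that $g^p(y)\in W'$ and $g^i(y)\notin W'$ for $0<i<p$. By Fact~\ref{fact:peano}(2), the points $y$ and $g^p(y)$ lie in a connected open set $W$ with $\overline W\subseteq W'$. A small open neighbourhood $O$ of $y$ then satisfies
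\[
O\cup g^p(O)\subseteq W,\qquad g^i(O)\cap W=\emptyset\ \text{ for }0<i<p.
\]
Consequently, for every $h\in G_W$ we have $\rho(hg,g)<\delta$, and
\begin{equation}\label{eq:return}
(hg)^p=hg^p\ \text{ on }O.
\end{equation}
The open set $g^p(O)$ contains a contracting point. We replace $O$ by a smaller nonempty open set, which need not contain $y$. By Remark~\ref{rem:mobile}, we can do this so that $G_W$ can map $g^p(O)$ into any nonempty open subset of $W$.

\emph{The sets.} Choose nonempty connected open sets $\Omega,\Omega'$ whose closures are disjoint and contained in $O$, and put $T=\overline\Omega\cup\overline{\Omega'}$. Let $\gamma\subseteq\Omega'$ be an arc joining two distinct mobile points $v_0,v_1$. Choose distinct contracting points $y_0,y_1\in\Omega$ and disjoint open sets $Q_i\subseteq\Omega$ with $y_i\in Q_i$. Let $T_i\subseteq Q_i$ be a compact neighbourhood of $y_i$ which $G_{Q_i}$ can map into any neighbourhood of $y_i$. Let $P_i$ be a nonempty open set with $\overline{P_i}\subseteq\Int T_i$.

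\emph{The perturbation.} Take $c\in G_W$ with $cg^p(O)\subseteq\Omega$. The images of $y_0,y_1,v_0,v_1$ under $cg^p$ are four distinct mobile points of $\Omega$. By Lemma~\ref{lem:move}, there is $k\in G_\Omega$ such that
\[
kcg^p(y_i)\in P_i\quad\text{and}\quad kcg^p(v_i)\in P_i\qquad(i=0,1).
\]
The preimage of $P_i$ under $kcg^p$ is a neighbourhood of $y_i$, so there is $c_i\in G_{Q_i}$ with $kcg^pc_i(T_i)\subseteq P_i$. Put
\[
h=kc\,(g^pc_0c_1g^{-p}),\qquad f=hg.
\]
The element in brackets belongs to $G_{g^p(O)}$, so $h\in G_W$. By \eqref{eq:return}, we have $f^p=kcg^pc_0c_1$ on $O$. The map $c_0c_1$ preserves $O$, fixes $v_0$ and $v_1$, and agrees with $c_i$ on $Q_i$. Therefore $f^p(T)\subseteq kcg^p(O)\subseteq k(\Omega)=\Omega$ and $f^p(T_i\cup\{v_i\})\subseteq P_i$, as required.
\end{proof}

\section{There is no generic homeomorphism}\label{sec:main}
\subsection*{The general statement}
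\begin{theorem}\label{thm:growth}
Suppose that $G$ is locally contracting, and let $b\colon\bN\to\bN$ be any function. Then for comeagre many $f\in G$ there is $\eps>0$ such that $\kappa(f,\eps,n)>b(n)$ for infinitely many $n$.
\end{theorem}
\begin{proof}
Let $M$ be the set of those $f\in G$ for which the conclusion fails. The open sets provided by Proposition~\ref{prop:crossings} have dense union, and countably many of them have the same union. So it is enough to show that $M\cap U$ is meagre whenever $U$ is open and every element of $U$ has an $\eps$-crossing, for a fixed $\eps$. The set $M\cap U$ is covered by the sets
\[
M_j=\{f\in U\mid \kappa(f,\eps/2,n)\leq b(n)\text{ for all }n\geq j\},\qquad j\in\bN.
\]
We check that each $M_j$ is nowhere dense. Let $U'\subseteq U$ be nonempty and open. By Proposition~\ref{prop:unbounded}, the function $\kappa(\,\cdot\,,\eps,L)$ is unbounded on $U'$ for some $L$. As $\kappa$ is non-decreasing in its last argument, we may assume that $L\geq j$. Choose $f\in U'$ with $\kappa(f,\eps,L)>b(L)$. By Lemma~\ref{lem:kappa}(1), all $f'$ close enough to $f$ satisfy $\kappa(f',\eps/2,L)>b(L)$. So a neighbourhood of $f$ misses $M_j$.
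\end{proof}

\begin{theorem}\label{thm:factors}
Let $X$ be a Peano continuum without local cut points, and let $G\leq\Homeo(X)$ be closed and locally contracting. For every continuous self-map $g$ of a Peano continuum, the set of factors of $g$ in $G$ is meagre. In particular, every conjugacy class of $G$ is meagre.
\end{theorem}
\begin{proof}
Put $b(n)=\kappa(g,1/(n+1),n)$. Let $f\in G$ be a factor of $g$ and let $\eps>0$. With $\eps'$ as in Lemma~\ref{lem:kappa}(3), we have $\kappa(f,\eps,n)\leq\kappa(g,\eps',n)\leq b(n)$ as soon as $1/(n+1)\leq\eps'$. So $f$ lies outside the comeagre set given by Theorem~\ref{theorem:growthalias}. Finally, every conjugate of an element $g\in G$ is a factor of $g$.
\end{proof}
\makeatletter
\def\@currentlabel{\ref{thm:growth}}\label{theorem:growthalias}
\makeatother

\subsection*{The examples}
A space $X$ is \emph{strongly locally homogeneous} if for every open $W$, the orbits of $\Homeo(X)_W$ on $W$ are open. In that case $\Homeo(X)_W$ is transitive on each connected open $W$, so every point is mobile.

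Call a closed subset $K$ of a Peano continuum \emph{thin} if it is nowhere dense and $W\setminus K$ is connected for every connected open $W$. Closed subsets of thin sets are thin. It suffices to test thinness on arbitrarily small connected open neighbourhoods of the points of $K$, by the argument for Fact~\ref{fact:peano}(4).

\begin{fact}\label{fact:spaces}\leavevmode
\begin{enumerate}
\item The Hilbert cube $Q$ is strongly locally homogeneous, and it is homeomorphic to the cone over $Q$ \textup{\cite{BP75,vM89}}.
\item A one-dimensional Peano continuum is homeomorphic to the Menger curve $\mu$ if and only if it has no local cut points and no nonempty planar open subsets \textup{\cite{And58}}. The curve $\mu$ is strongly locally homogeneous and contains a thin Cantor set. Every homeomorphism between thin subsets of $\mu$ extends to a homeomorphism of $\mu$ \textup{\cite{MOT86,Bes88}}.
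\item Call a subset of the $2$-sphere a \emph{carpet} if it is a nowhere dense Peano continuum whose complementary domains are bounded by pairwise disjoint Jordan curves, its \emph{peripheral circles}. Carpets have no local cut points. Any homeomorphism from a peripheral circle of one carpet onto a peripheral circle of another extends to a homeomorphism of the carpets \textup{\cite{Why58}}.
\item The Sierpi\'nski carpet $X$ has a dense subset $D$ and a base of connected open sets $W$ such that any point of $D\cap W$ can be mapped to any other by an element of $\Homeo(X)_W$ \textup{\cite{Bre66}}.
\end{enumerate}
\end{fact}

\begin{proposition}\label{prop:examples}
Each space $X$ listed in the Main Theorem is a Peano continuum without local cut points, and $\Homeo(X)$ is locally contracting.
\end{proposition}
\begin{proof}
All these spaces are Peano continua. Put $G=\Homeo(X)$.

\emph{Manifolds.} In dimension at least two, balls and half-balls remain connected when a point is removed, so there are no local cut points. If $W$ is connected and open, then $W\setminus\partial X$ is a connected manifold which is dense in $W$, and $G_W$ acts transitively on it. So interior points are mobile. Radial homeomorphisms supported in small balls show that they are contracting.

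\emph{Hilbert cube manifolds.} Strong local homogeneity passes from $Q$ to $X$ through charts, so all points are mobile. Since $Q$ is homogeneous, Fact~\ref{fact:spaces}(1) shows that each $x\in X$ is the vertex of arbitrarily small open neighbourhoods which are open cones over $Q$. Such a cone is connected after its vertex is removed, so $x$ is not a local cut point. Radial homeomorphisms supported in these cones show that $x$ is contracting.

\emph{The Menger curve.} By Fact~\ref{fact:spaces}(2), there are no local cut points and all points are mobile. By homogeneity, it is enough to find one contracting point in some copy of $\mu$.

Split a thin Cantor set in $\mu$ into two Cantor sets $Z^-$ and $Z^+$. Take copies $(C_j,Z_j^-,Z_j^+)$ of $(\mu,Z^-,Z^+)$ for $j\in\bN$. Glue $Z_j^+$ to $Z_{j+1}^-$, using the same homeomorphism $Z^+\to Z^-$ for every $j$. Let $Y$ be the one-point compactification of the resulting space. The tails $Y_j=\{\infty\}\cup\bigcup_{i\geq j}C_i$ form a base of connected neighbourhoods of $\infty$.

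The spaces $Y$ and $C_j\cup C_{j+1}$ are Peano continua. They are one-dimensional by the countable sum theorem. Each of their nonempty open subsets contains a nonempty open subset of a copy of $\mu$, and so is not planar. To exclude local cut points, we use Fact~\ref{fact:peano}(4). At $\infty$, the sets $Y_j\setminus\{\infty\}$ are connected. At a glued point $x$, take the union of two small connected open neighbourhoods of $x$, one in each of the two copies. Each stays connected when $x$ is removed, and they still meet, because a Cantor set has no isolated points. All other points have neighbourhoods inside a single copy. Thus $Y$ and $C_j\cup C_{j+1}$ are homeomorphic to $\mu$.

The set $Z_j^-\cup Z_{j+1}^+$ is thin in $C_j\cup C_{j+1}$, as this can be tested locally. So there is a homeomorphism $C_j\to C_j\cup C_{j+1}$ which is the identity on $Z_j^-$ and agrees on $Z_j^+$ with the shift $C_j\to C_{j+1}$. Extend it by the identity on $C_i$ for $i<j$, by the shift on $C_i$ for $i>j$, and by $\infty\mapsto\infty$. We obtain a homeomorphism of $Y$ which is the identity outside $Y_j$, and whose $n$-th power maps $Y_{j+1}$ onto $Y_{j+1+n}$. Hence $\infty$ is contracting.

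\emph{The Sierpi\'nski carpet.} There are no local cut points by Fact~\ref{fact:spaces}(3). Regard $X$ as a subset of the sphere, and collapse the closure of each complementary domain to a point. By Moore's theorem, the quotient is a sphere $\Sigma$. The quotient map $q\colon X\to\Sigma$ is one-to-one over the complement of the countable set $P$ of collapsed points. Call a closed disc $\Delta\subseteq\Sigma$ \emph{good} if $\partial\Delta\cap P=\emptyset$. In that case $q^{-1}(\Delta)$ is a carpet, and $q^{-1}(\partial\Delta)$ is one of its peripheral circles. The set $X_0=q^{-1}(\Sigma\setminus P)$ is dense in $X$. Each $x\in X_0$ has a neighbourhood base consisting of preimages of good discs around $q(x)$.

Let $\Delta$ be good, and let $\Delta_1,\Delta_2\subseteq\Int\Delta$ be good. Fix two points of $\partial\Delta$. For $i=1,2$, cut the annulus $\Delta\setminus\Int\Delta_i$ into two good discs by two disjoint arcs which start at these points and avoid $P$. This gives two decompositions of $\Delta$ into three good discs. Choose a homeomorphism between their boundary graphs which is the identity on $\partial\Delta$ and respects the three discs. Extending it over their preimages by Fact~\ref{fact:spaces}(3), we obtain an element of $G_{q^{-1}(\Int\Delta)}$ which maps $q^{-1}(\Delta_1)$ onto $q^{-1}(\Delta_2)$.

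It follows that every open $W$ containing a point $x\in X_0$ contains an open $W_1\ni x$ and a neighbourhood $B$ of $x$ such that $G_{W_1}$ can map $B$ into any nonempty open subset of $W_1$. It remains to see that $x$ is mobile. Let $W$ be connected and let $O\subseteq W$ be nonempty and open. Applying Fact~\ref{fact:spaces}(4) along a finite chain of basic sets in $W$, we find $u\in G_W$ with $u(W_1)\cap O\neq\emptyset$. Now move $x$ into $W_1\cap u^{-1}(O)$ and apply $u$. Thus all points of $X_0$ are contracting.
\end{proof}

Theorem~\ref{thm:factors} and Proposition~\ref{prop:examples} together prove the Main Theorem.

\begin{remark}
For a manifold, we only used homeomorphisms which are products of ones compactly supported in Euclidean open subsets of the interior. So the Main Theorem holds in every closed subgroup containing these. This includes the orientation-preserving homeomorphisms of $S^n$ and the homeomorphisms of $[0,1]^n$ fixing the boundary pointwise, for all $n\geq2$.\fin
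\end{remark}

\begin{remark}
If $G$ has a dense conjugacy class, then every conjugation-invariant Baire measurable map from $G$ to a Polish space is constant on a comeagre set, by the topological zero--one law. If all classes are also meagre, such a map cannot be a complete invariant on any comeagre set. By \cite{GW01}, this applies to the Hilbert cube and to the orientation-preserving homeomorphisms of even-dimensional spheres.\fin
\end{remark}

\begin{remark}
Local cut points cannot be allowed in Theorem~\ref{thm:factors}: the homeomorphism group of the circle is locally contracting and has non-meagre conjugacy classes. The higher-dimensional Menger compacta are strongly locally homogeneous and have no local cut points \cite{Bes88}, so Theorem~\ref{thm:entropy} applies to them. We expect that the gluing construction above shows that their groups are locally contracting, but we have not verified this.\fin
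\end{remark}

\end{document}
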